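\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\cR{{\mathcal R}}
\def\cS{{\mathcal S}}
\def\cH{{\mathcal H}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{prob}[prop]{Problem}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}

\title{Regularity of $G_2$-Laplacian flows with bounded torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Along a Laplacian flow of closed $G_2$-structures with bounded torsion and bounded volume, we bound the Ricci curvature in $L^4$ and the Riemann curvature in $L^2$, uniformly in time. From these estimates we derive the $G_2$ counterpart of the Hamilton-Tian conjecture. At a finite singular time the flow converges smoothly off a closed null set. It also has a unique Gromov-Hausdorff limit, whose singular set has finite $3$-dimensional Hausdorff measure. At infinite time the flow either collapses or subconverges to a torsion-free $G_2$-space whose singular set has the same property.
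\end{abstract}

\tableofcontents

\section{Introduction}

This paper describes the limit of Bryant's Laplacian flow when its torsion stays bounded.

Let $M$ be a closed connected $7$-manifold. A closed $G_2$-structure $\varphi$ on $M$ determines a metric $g$, a $4$-form $\psi=*\varphi$ and a torsion $2$-form $\tau=d^*\varphi$. The scalar curvature of $g$ is $-\frac12|\tau|^2$, and $\tau$ vanishes exactly when $\varphi$ is parallel. The Laplacian flow \cite{Br}
\begin{equation}\label{flow}
\frac{\partial\varphi}{\partial t}\,=\,d\tau,\qquad \varphi(0)=\varphi_0,\qquad d\varphi_0=0,
\end{equation}
has a unique solution on a maximal interval $[0,T)$, see \cite{BX}. Our standing assumption is
\begin{equation}\label{torsion}
\sup_{M\times[0,T)}|\tau|\,\le\,K .
\end{equation}

Lotay and Wei \cite{LW} showed that the flow continues as long as $d\tau$ is bounded, and they raised the question of controlling it by \eqref{torsion} alone. For Ricci flows with bounded scalar curvature, such control takes the form of convergence outside a set of codimension four. This is a theorem of Bamler \cite{Ba}. It contains the Hamilton-Tian conjecture, which was proved by Tian-Zhang \cite{TZ} in complex dimension at most three, and also by Chen-Wang \cite{CW} in general. The corresponding form of the question of Lotay and Wei is the following.

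\begin{prob}\label{problem}
Assume \eqref{torsion}. Does $\varphi(t)$ converge, as $t\to T$, to a closed $G_2$-structure with singularities of codimension at least four? If $T=\infty$ and the flow neither collapses nor has unbounded volume, are its limits torsion-free?
\end{prob}

Several results are known under \eqref{torsion}. G. Chen \cite{Ch} proved noncollapsing in finite time, and showed that blow-ups at points of maximal curvature are torsion-free. Fine-Yao \cite{FY} extended the flows which come from hypersymplectic $4$-manifolds. Li-Li-Zheng \cite{LLZ} extended the flow under an additional integral bound on the Weyl tensor. Li-Ma-Zheng \cite{LMZ} developed a compactness theory for solitons. Closest to this paper is the recent work of He-Yan \cite{HY}, who proved a pseudolocality theorem. To our knowledge, neither uniform integral bounds on the curvature nor the convergence asked for in Problem \ref{problem} were known. The Ricci flow theory does not apply as it stands. The metric evolves by $-2\Ric$ plus a quadratic expression in $\tau$, and second derivatives of this expression enter the evolution of the scalar curvature.

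We solve Problem \ref{problem}, with limits of the following kind.

\begin{defi}\label{space}
A singular closed $G_2$-space is a compact length space $Y=\cR\sqcup\cS$ with these properties.
\begin{itemize}
\item[(i)] $\cR$ is an open subset and a smooth connected $7$-manifold. It carries a smooth closed $G_2$-structure $\varphi_Y$, and $Y$ is the metric completion of $(\cR,g_{\varphi_Y})$.
\item[(ii)] Every tangent cone is a metric cone, with a torsion-free $G_2$-structure on its regular part.
\item[(iii)] $\cH^3(\cS)<\infty$. Outside a set of Hausdorff dimension at most $2$, each point of $\cS$ has a tangent cone $\RR^3\times\CC^2/\Gamma$, with $\Gamma\subset SU(2)$ finite and nontrivial.
\end{itemize}
We say that $(M,\varphi(t_i))$ converges to $Y$ in the Cheeger-Gromov sense if it converges in the Gromov-Hausdorff sense and, through compatible embeddings of an exhaustion of $\cR$ into $M$, the forms $\varphi(t_i)$ converge to $\varphi_Y$ in $C^\infty_{\rm loc}(\cR)$.
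\end{defi}

Our two main theorems treat finite and infinite time.

\begin{theo}\label{finite}
Assume \eqref{torsion} and $T<\infty$. There is a closed set $\Sigma\subset M$ of measure zero such that $\varphi(t)$ converges in $C^\infty_{\rm loc}(M\setminus\Sigma)$ to a closed $G_2$-structure $\varphi(T)$. The metric completion $Y$ of $(M\setminus\Sigma,g(T))$ is a singular closed $G_2$-space with regular part $M\setminus\Sigma$, and $(M,g(t))\to Y$ in the Gromov-Hausdorff sense as $t\to T$.
\end{theo}

\begin{theo}\label{infinite}
Assume \eqref{torsion}, $T=\infty$ and $\sup_t\vol_{g(t)}(M)<\infty$. Let $t_i\to\infty$.
\begin{itemize}
\item[(a)] If $\diam(M,g(t_i))\to\infty$, then $\sup_x\vol_{g(t_i)}B_{g(t_i)}(x,1)\to0$.
\item[(b)] Otherwise a subsequence of $(M,\varphi(t_i))$ converges in the Cheeger-Gromov sense to a singular closed $G_2$-space $Y$, and $\varphi_Y$ is torsion-free.
\end{itemize}
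\end{theo}

\begin{rema}
No subsequence is taken in Theorem \ref{finite}. We do not decide whether a flow satisfying \eqref{torsion} can have $T<\infty$. Thus we settle the partial regularity form of the question of Lotay and Wei, and not its extension form.
\end{rema}

Both theorems rest on the next estimate. It needs no assumption on the diameter and no noncollapsing. When $T<\infty$, the volume bound in it follows from \eqref{torsion}.

\begin{theo}\label{L4}
Assume \eqref{torsion} and $\vol_{g(t)}(M)\le V$ on $[0,T)$. There is $C=C(\varphi_0,K,V)$ such that
\begin{equation}\label{L4bound}
\int_M\big(|\Ric|^4+|\nabla\tau|^4+|\nabla^2\tau|^2+|\Rm|^2\big)\,dv\,\le\,C,\qquad\forall\,t\in[0,T).
\end{equation}
If $T=\infty$, then as $t\to\infty$
\begin{equation}\label{decay}
\int_M\big(|\tau|^2+|\nabla\tau|^2\big)\,dv\to0,\qquad \int_M|\Rm|^2dv\to-16\pi^2\,\big\langle p_1(M)\cup[\varphi_0],[M]\big\rangle .
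\end{equation}
\end{theo}

The plan of the proof is due to Tian and Zhang \cite{TZ}. Along the K\"ahler-Ricci flow, they combine Perelman's bounds on the Ricci potential with a Chern-Weil bound on $\int|\Rm|^2$ and an interpolation inequality, and obtain an $L^4$ bound on the Ricci curvature. They then use Cheeger-Colding theory for integral Ricci bounds, which needs an exponent above half the real dimension. In our setting $\tau$ takes the place of the gradient of the Ricci potential, the fixed class $[\varphi_0]$ takes the place of the K\"ahler class, and $4>7/2$. For related integral estimates under the Ricci flow, see Simon \cite{Si} and Huang-Zhang \cite{HZ}.

Two new difficulties arise. First, the last energy estimate in \cite{TZ} concerns a $1$-form, whose Weitzenb\"ock formula involves only the Ricci tensor. Ours concerns the $2$-form $v=\partial_t\tau$, for which the Weyl tensor appears and cannot be absorbed. We replace $\int|v|^2$ by the indefinite quantity $-\int v\wedge v\wedge\varphi$, whose evolution can be computed by exterior calculus alone. Second, we need pseudolocality backward in time as well as forward. We deduce both directions from the $L^4$ bound.

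Section 2 recalls the results that we quote. Section 3 proves regularity under integral curvature bounds, and Section 4 establishes those bounds. The main theorems are proved in Section 5.

\section{Closed $G_2$-structures and integral Ricci bounds}

We write $B_t$, $d_t$ and $\vol_t$ for the balls, distance and volume of $g(t)$, and $\omega$ for the volume of the unit ball of $\RR^7$. The symbol $O(f)$ denotes a tensor whose norm is at most a universal multiple of $f$. The constants $C$ and $c$ may change from line to line.

\subsection{Basic formulas}

The facts in this paragraph can be found in \cite{Br,LW}. Two-forms split as $\Lambda^2=\Lambda^2_7\oplus\Lambda^2_{14}$, where $\Lambda^2_{14}=\mathfrak g_2$, and
\begin{equation}\label{split}
\beta\wedge\varphi=2*\pi_7\beta-*\pi_{14}\beta,\qquad|\beta\wedge\psi|^2=3|\pi_7\beta|^2 .
\end{equation}
Put $\sigma=d\tau$. Then
\begin{equation}\label{structure}
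d\psi=\tau\wedge\varphi,\qquad\tau\wedge\psi=0,\qquad d^*\tau=0,\qquad\sigma\wedge\psi=|\tau|^2dv .
\end{equation}
In particular $|\tau|^2\le C|\sigma|\le C|\nabla\tau|$. The tensor $\nabla\varphi$ is a contraction of $\tau$ with $\psi$, and $\Ric$ is linear in $\sigma$ and $\tau\otimes\tau$. Hence
\begin{equation}\label{pointwise}
\nabla\varphi=O(|\tau|),\qquad\nabla^2\varphi=O(|\nabla\tau|),\qquad\Ric=O(|\sigma|).
\end{equation}
Along the flow $[\varphi(t)]=[\varphi_0]$, and
\begin{equation}\label{evolution}
\partial_tg=-2\Ric+O(|\tau|^2),\qquad\partial_tdv=\tfrac13|\tau|^2dv,\qquad\chi:=\partial_t\psi=-*\sigma+\tfrac13|\tau|^2\psi .
\end{equation}
So $\partial_tg$ and $\chi$ are $O(|\sigma|)$.

Set $\Theta=(|\Rm|+|\nabla\tau|)^{1/2}$. Since $\partial_tg=O(\Theta^2)$, the metrics are uniformly equivalent on any region where $\Theta\le C\rho^{-1}$ during a time $\rho^2$. The local Shi-type estimate \cite[Theorem 2.1]{Ch} therefore takes the following form. If $\Theta\le\rho^{-1}$ on $B_s(y,\rho)\times[s-\rho^2,s]$, then at time $s$
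\begin{equation}\label{Shi}
|\nabla^k\Rm|+|\nabla^{k+1}\tau|\,\le\,C_k\,\rho^{-2-k}\quad\text{on }B_s(y,c_0\rho),
\end{equation}
where $c_0>0$ and $C_k$ are universal.

We also use the noncollapsing theorem \cite[Theorem 4.2]{Ch}. It applies to flows $\partial_tg=-2\Ric+E$ with $E$ bounded, and to balls on which the scalar curvature is bounded above. Our scalar curvature is nonpositive. So if \eqref{torsion} holds and $T<\infty$, there is $\kappa>0$ with
\begin{equation}\label{noncollapsing}
\vol_tB_t(x,r)\,\ge\,\kappa r^7,\qquad\forall\,x\in M,\ r\le1,\ t<T .
\end{equation}

\subsection{Seven-manifolds with integral bounds on Ricci curvature}

\begin{theo}[Petersen-Wei \cite{PW}]\label{PW}
Let $(N,g)$ be a closed $7$-manifold, $p>7/2$, $x\in N$ and $d=d(x,\cdot)$. Then $\Delta d\le6/d+e$ in the sense of distributions, where $e\ge0$ and $\int e^{2p}\le C_p\int|\Ric|^p$. For $0<r_1<r_2$,
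\begin{equation}\label{comparison}
\Big(\frac{\vol B(x,r_2)}{r_2^7}\Big)^{\frac1{2p}}-\Big(\frac{\vol B(x,r_1)}{r_1^7}\Big)^{\frac1{2p}}\le C_p\Big(r_2^{2p-7}\int_N|\Ric|^p\Big)^{\frac1{2p}} .
\end{equation}
\end{theo}

Let $\mathcal M(\Lambda,\kappa)$ be the class of closed $7$-manifolds with $\int|\Ric|^4\le\Lambda$ and $\vol B(x,r)\ge\kappa r^7$ for all $x$ and all $r\le1$. It is preserved by the rescalings $g\mapsto r^{-2}g$ with $r\le1$. By \eqref{comparison}, its members satisfy $\vol B(x,r)\le C(\Lambda)r^7$ for $r\le1$.

\begin{theo}[{Tian-Zhang \cite[Section 2]{TZ}}]\label{TZ}
The class $\mathcal M(\Lambda,\kappa)$ has the following properties.
\begin{itemize}
\item[(i)] Members of diameter at most $D$ satisfy $\|f\|_{L^{14/5}}^2\le C(\Lambda,\kappa,D)\int(|\nabla f|^2+f^2)$.
\item[(ii)] There are $\eta_0,r_0>0$ such that, if $r\le r_0$ and $\vol B(x,r)\ge(1-\eta_0)\omega r^7$, then the $C^{1/8}$ harmonic radius at $x$ is at least $r/2$.
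\item[(iii)] Every sequence in the class has a subsequence with a pointed Gromov-Hausdorff limit $Y$, and the volumes of balls converge to their $\cH^7$-measures. Every tangent cone of $Y$ is a metric cone and splits off its lines.
\item[(iv)] The set $\cR$ of points of $Y$ with tangent cone $\RR^7$ is open and convex, and $\cS=Y\setminus\cR$ has codimension at least $2$. The set $\cR$ is a manifold, the metrics converge on it in $C^{1/8}_{\rm loc}$, and the limit metric induces the distance of $Y$.
\end{itemize}
\end{theo}

Iterated tangent cones of $Y$ are again limits of members of $\mathcal M(\Lambda,\kappa)$, so (iii) and (iv) apply to them. Let $\cS_k$ be the set of points at which no tangent cone splits off $\RR^{k+1}$. The dimension reduction of Cheeger-Colding \cite[Theorem 4.7]{CC} needs only the cone and splitting properties in (iii), and gives
\begin{equation}\label{strata}
\dim_{\cH}\cS_k\,\le\,k .
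\end{equation}

\section{Regularity under the Laplacian flow}

Fix $K,\Lambda,\kappa,D$. We call a compact interval $J\subset[0,T)$ \emph{controlled} if at every time in $J$
\[
|\tau|\le K,\qquad\int_M\big(|\Ric|^4+|\partial_tg|^4+|\Rm|^2\big)dv\le\Lambda,\qquad(M,g)\in\mathcal M(\Lambda,\kappa),\qquad\diam\le D .
\]
The constants in this section depend only on $K,\Lambda,\kappa,D$. By \eqref{evolution}, the volume forms at times $s,t\in J$ differ by a factor at most $e^{K^2|t-s|}$.

\subsection{Transport of Lipschitz functions}

We have no pointwise bound on $\partial_tg$, so we compare different time slices through the heat equation. Bamler-Zhang \cite{BZ} use heat solutions for this purpose under the Ricci flow. Here the $L^4$ bound lets us run the heat equation in either direction of time.

Let $s\in J$ and let $u$ be a Lipschitz function on $M$. The \emph{transport} of $u$ from time $s$ is the function $b$ on $M\times J$ defined by
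\[
b(\cdot,s)=u,\qquad\partial_tb=\Delta_{g(t)}b\quad(t>s),\qquad\partial_tb=-\Delta_{g(t)}b\quad(t<s).
\]

\begin{lemm}\label{transport}
There is $h_0>0$ with the following property. Let $J$ be controlled, let $s,t\in J$ with $h=|t-s|\le h_0$, and suppose $|\nabla u|_{g(s)}\le1$. Then
\[
|\nabla b(\cdot,t)|_{g(t)}\le1+Ch^{1/8},\qquad\int_M\big(b(\cdot,t)-u\big)^2dv_s\le Ch\Big(\int_M|\nabla u|^2dv_s+h^4\Big).
\]
\end{lemm}

\begin{proof}
By approximation we may take $u$ smooth. Use $h$ as the time variable, so that $\partial_hb=\Delta b$. The Sobolev inequality in Theorem \ref{TZ}(i) holds at each time, and $|\partial_h\log dv|\le K^2$. Moser iteration then shows that the solution operator from time $h'$ to time $h\le1$ maps $L^4$ to $L^\infty$ with norm at most $C(h-h')^{-7/8}$. By the Bochner formula,
\[
(\partial_h-\Delta)|\nabla b|^2\,\le\,\big(2|\Ric|+|\partial_tg|\big)|\nabla b|^2,
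\]
and the coefficient on the right is bounded in $L^4$. Put $m(h)=\sup_M|\nabla b|^2$. The maximum principle and Duhamel's formula give
\[
m(h)\,\le\,1+C\int_0^h(h-h')^{-7/8}m(h')\,dh' .
\]
The first estimate follows when $h_0$ is small. We may assume that it gives $|\nabla b|\le2$.

Now put $y(h)=\int|\nabla b|^2dv$. By H\"older's inequality and the gradient bound,
\[
y'+2\int(\Delta b)^2\,\le\,C\int|\partial_tg||\nabla b|^2\,\le\,C\Big(\int|\nabla b|^{8/3}\Big)^{3/4}\le\,Cy^{3/4}.
\]
Thus $y(h)\le C(y(0)+h^4)$, and then $\int_0^h\!\int(\Delta b)^2\le C(y(0)+h^4)$. Since $b-u=\int_0^h\Delta b\,dh'$, the second estimate follows from the Cauchy-Schwarz inequality.
\end{proof}

\subsection{Pseudolocality in both directions of time}

The next theorem should be compared with Perelman's pseudolocality theorem \cite{Pe}, its backward versions in \cite{BZ,CW}, and the theorem of He-Yan \cite{HY}. The choice of an almost maximal point in its proof follows \cite{Pe}.

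\begin{theo}\label{pseudo}
There are $\eta,c,r_1>0$ with the following property. Let $J$ be controlled, $r\le r_1$ and $[t-r^2,t]\subset J$. If $\vol_tB_t(x,r)\ge(1-\eta)\omega r^7$, then
\[
\Theta\,\le\,(cr)^{-1}\quad\text{on}\quad B_t(x,cr)\times\big(J\cap[t-c^2r^2,t+c^2r^2]\big).
\]
\end{theo}

\begin{proof}
Put $\eta=\eta_0/4$, and fix $\epsilon\in(0,\frac1{20})$ with $(1-2\eta)(1-10\epsilon)^7\ge1-3\eta$. We shall choose $\delta\in(0,1)$ small, and then $r_1\le\min(r_0,1)$ small. Let
\[
J'=J\cap[t-\delta r^2,t+\delta r^2],\qquad u=\big(r-d_t(x,\cdot)\big)_+,
\]
and let $b$ be the transport of $u$ from time $t$. Note that $0\le b\le r$.

\medskip\noindent
\emph{Step 1. If $s\in J'$ and $b(y,s)\ge(1-2\epsilon)r$, then $\vol_sB_s(y,r)\ge(1-\eta_0)\omega r^7$.}

Let $u'=(r-d_s(y,\cdot))_+$, and let $b'$ be the value at time $t$ of its transport from time $s$. By Lemma \ref{transport}, for $r_1$ small, $b(\cdot,s)$ is $(1+\epsilon)$-Lipschitz for $g(s)$ and $b'$ is $(1+\epsilon)$-Lipschitz for $g(t)$. The functions $u$ and $u'$ have Dirichlet energy at most $Cr^7$. So the same lemma shows that the set
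\[
Z=\{|b(\cdot,s)-u|>\epsilon r\}\cup\{|b'-u'|>\epsilon r\}
\]
has volume at most $C\delta\epsilon^{-2}r^7$ in either metric. For $\delta$ small, noncollapsing provides a point $z\in B_s(y,\epsilon r)\setminus Z$.

We have $b(z,s)\ge(1-4\epsilon)r$, so $u(z)\ge(1-5\epsilon)r$ and $d_t(x,z)\le5\epsilon r$. Also $b'(z)\ge u'(z)-\epsilon r\ge(1-2\epsilon)r$. Hence on $B_t(x,(1-10\epsilon)r)$,
\[
b'\,\ge\,(1-2\epsilon)r-(1+\epsilon)(1-5\epsilon)r\,>\,\epsilon r .
\]
At points of this ball outside $Z$ we get $u'>0$. In other words,
\[
B_t\big(x,(1-10\epsilon)r\big)\setminus Z\,\subset\,B_s(y,r).
\]
By \eqref{comparison} with $p=4$, the ball on the left has $g(t)$-volume at least $(1-2\eta)(1-10\epsilon)^7\omega r^7$ when $r_1$ is small. Therefore
\[
\vol_sB_s(y,r)\,\ge\,e^{-K^2r^2}(1-3\eta)\omega r^7-C\delta\epsilon^{-2}r^7 .
\]
Step 1 follows for small $\delta$ and $r_1$, which are now fixed.

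\medskip
Define a continuous weight on $M\times J'$ and a finite number by
\[
w(y,s)=\min\Big\{\big(b(y,s)-(1-2\epsilon)r\big)_+,\ \sqrt{s-t+\delta r^2}\Big\},\qquad Q=\max_{M\times J'}\Theta w .
\]

\noindent
\emph{Step 2. There is $Q_0\ge1$ such that, if $w(y,s)>0$ and $\lambda=w(y,s)/\max(Q,Q_0)$, then}
\begin{equation}\label{cylinder}
\Theta\,\le\,2/\lambda\quad\text{on}\quad\overline{B_s(y,\lambda)}\times\big(J'\cap[s-\lambda^2,s+\lambda^2]\big).
\end{equation}

By the definition of $Q$, we have $\Theta\le2/\lambda$ wherever $w\ge w(y,s)/2$. Write $B$ for the closed ball in \eqref{cylinder}. Since $|\nabla b|\le2$, this inequality for $w$ holds on $B\times\{s\}$ if $Q_0\ge4$. Let $I$ be the largest subinterval of $J'\cap[s-\lambda^2,s+\lambda^2]$ which contains $s$ and on which $\Theta\le4/\lambda$ throughout $B$.

On $B\times I$ the metrics are uniformly equivalent. So at each time in $I$ the oscillation of $b$ over $B$ is at most $C\lambda$. Put $\zeta=(\lambda-d_s(y,\cdot))_+$ and $\beta=b-b(y,s)$. The equation for $b$ gives, on $I$,
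\[
\Big|\frac{d}{ds'}\int\beta\zeta\,dv_{s'}\Big|\,\le\,\int|\nabla b||\nabla\zeta|\,dv_{s'}+K^2\int|\beta|\zeta\,dv_{s'}\,\le\,C\lambda^7 .
\]
At $s'=s$ we have $|\int\beta\zeta|\le C\lambda^9$, so the same bound holds on all of $I$. Noncollapsing gives $\int\zeta\ge c\lambda^8$. Together with the oscillation bound, this yields $|\beta|\le C\lambda$ on $B\times I$. The square root in the definition of $w$ differs from its value at $s$ by at most $\lambda$ there. Hence
\[
w\,\ge\,w(y,s)-C_1\lambda\quad\text{on }B\times I,
\]
where $C_1$ is independent of $Q_0$. Taking $Q_0=\max(4,2C_1)$, we obtain $\Theta\le2/\lambda$ on $B\times I$. By continuity $I$ is the whole interval, and \eqref{cylinder} is proved.

\medskip\noindent
\emph{Step 3. The number $Q$ is bounded by a uniform constant.}

Otherwise there is a sequence of flows and choices of $J,x,t,r$, all with the same $K,\Lambda,\kappa,D$, along which $Q\to\infty$. Let $(y,s)$ realize $Q$. In Step 2 we then have $\lambda=1/\Theta(y,s)$, and $\lambda\le r/Q$. Since $s-t+\delta r^2\ge w(y,s)^2\ge\lambda^2$, the region in \eqref{cylinder} contains the whole backward interval $[s-\lambda^2,s]$.

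Rescale so that the metric becomes $\lambda^{-2}g(s)$. By \eqref{Shi} and noncollapsing, a ball of fixed radius about $y$ subconverges smoothly. By Step 1 and Theorem \ref{TZ}(ii), the rescaled harmonic radius at $y$ is at least $Q/2$. So the limit is flat, and the rescaled curvature at $y$ tends to zero. The rescaled torsion is at most $K\lambda\to0$ and its second derivatives are bounded, so its first derivative at $y$ tends to zero as well. This contradicts $\lambda\Theta(y,s)=1$.

\medskip
Finally, $w(x,t)=\min(2\epsilon,\sqrt\delta)\,r$. The theorem follows from Step 3 and from \eqref{cylinder} applied at $(x,t)$.
\end{proof}

\subsection{Structure of the limit}

\begin{theo}\label{limit}
Suppose that the intervals $[t_i-h,t_i]$ are controlled, where $h>0$ and $K,\Lambda,\kappa,D$ do not depend on $i$. Then a subsequence of $(M,\varphi(t_i))$ converges in the Cheeger-Gromov sense to a singular closed $G_2$-space.
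\end{theo}

The proof occupies the rest of this section. Pass to a subsequence with a Gromov-Hausdorff limit $Y=\cR\sqcup\cS$, as in Theorem \ref{TZ}. By a \emph{blow-up limit} we mean a pointed limit of a subsequence of the $(M,g(t_i))$, rescaled by factors tending to infinity. A diagonal argument shows that all iterated tangent cones of $Y$ are blow-up limits.

Let $y$ be a regular point of $Y$ or of a blow-up limit. By volume convergence, Theorem \ref{pseudo} applies to a small fixed ball about points converging to $y$. Then \eqref{Shi} bounds all derivatives of the curvature and the torsion near these points, and hence all derivatives of the $3$-forms. After passing to a subsequence, the convergence on the regular part is smooth and the $3$-forms converge to a closed $G_2$-structure. On a blow-up limit it is torsion-free, because the rescaled torsions tend to zero. With Theorem \ref{TZ}(iii) and (iv), this gives (i) and (ii) of Definition \ref{space}. Property (iii) follows from the next two lemmas.

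\begin{lemm}\label{cones}
Let $X=\RR^k\times C(Z)$ be a blow-up limit, where $C(Z)$ is a metric cone with vertex $o$. If $k\ge4$, then $X=\RR^7$. If $k=3$, then $X=\RR^3\times\CC^2/\Gamma$, where $\Gamma\subset SU(2)$ and $|\Gamma|\le\omega/\kappa$.
\end{lemm}

\begin{proof}
We use downward induction on $k$. For $k\ge6$ the assertion holds because the singular set has codimension at least $2$. Let $3\le k\le5$. At a point off the axis $\RR^k\times\{o\}$, the tangent cones split off $\RR^{k+1}$, so they are Euclidean. Thus $X$ is smooth and torsion-free off the axis, and in particular Ricci-flat.

It follows that $Z$ is a closed manifold of dimension $6-k\le3$ with $\Ric_Z=(5-k)g_Z$. It is connected by Theorem \ref{TZ}(iv). So $Z$ is a spherical space form or a circle. In the latter case its length is at most $2\pi$, by \eqref{comparison}. Hence $X$ is flat off the axis, and its holonomy group is a subgroup of $G_2$ which fixes $\RR^k$ pointwise.

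The stabilizer in $G_2$ of two independent vectors is $SU(2)$. It acts trivially on a $3$-plane, and in the standard way on the orthogonal complement $\CC^2$. So no nontrivial element of $G_2$ fixes a $4$-plane pointwise. For $k\ge4$ the holonomy is therefore trivial, and $Z$ is the unit sphere. For $k=3$ we get $Z=S^3/\Gamma$, where $\Gamma\subset SU(2)$ is the holonomy group. The bound on $|\Gamma|$ follows from noncollapsing.
\end{proof}

Consequently $\cS=\cS_3$, and each point of $\cS\setminus\cS_2$ has a tangent cone $\RR^3\times\CC^2/\Gamma$ with $\Gamma\ne1$. By \eqref{strata}, it remains to bound $\cH^3(\cS\setminus\cS_2)$. Passing to a subsequence, let $\nu$ be the weak limit on $Y$ of the measures $|\Rm|^2dv_{t_i}$. Its mass is at most $\Lambda$. The slicing argument below adapts that of Cheeger-Colding-Tian \cite{CCT}; see also \cite{CT}.

\begin{lemm}\label{density}
There is $c>0$ such that $\limsup_{r\to0}r^{-3}\nu(B(y,r))\ge c$ for all $y\in\cS\setminus\cS_2$.
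\end{lemm}

\begin{proof}
Let $r_j\to0$ be scales which produce the tangent cone $X=\RR^3\times\CC^2/\Gamma$ at $y$. Choose $i_j$ growing fast, and points $p_j$, such that $M_j=(M,r_j^{-2}g(t_{i_j}),p_j)$ converges to $X$ and
\begin{equation}\label{nu}
\int_{B(p_j,3)\subset M_j}|\Rm|^2dv\,\le\,r_j^{-3}\nu\big(B(y,4r_j)\big)+r_j .
\end{equation}
Let $z:X\to\RR^3$ be the projection and $\rho$ the distance to the axis. There are smooth maps $z_j$ and $\rho_j$ on $B(p_j,3)$, with uniformly bounded gradients, which converge uniformly to $z$ and $\rho$, and which agree with them on $\{\frac12\le\rho\le2,\ |z|\le2\}$ under the embeddings given by smooth convergence. To obtain them, embed $X$ and all $M_j$ in a metric space which realizes the convergence. Extend $z$ and $\rho$ to Lipschitz maps on that space, restrict them to $M_j$, and mollify. Then patch with the exact $z$ and $\rho$ by a fixed cut-off supported off the axis.

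Let $j$ be large, and let $a$ be a regular value of $z_j$ with $|a|<1$. Then
\[
W_a=\{z_j=a,\ \rho_j\le1\}\cap B(p_j,3)
\]
is a compact oriented $4$-manifold with boundary $\{a\}\times S^3/\Gamma$. The $G_2$-structure makes $TM|_{W_a}$ a spin bundle, and $\frac12p_1$ is an integral class for spin bundles. So the integral over $W_a$ of the Chern-Weil form of $\frac12p_1$ is equal, modulo $\ZZ$, to the Chern-Simons invariant of the connection on $\partial W_a$, see \cite{CS}.

As $j\to\infty$, the $G_2$-structure and the connection along $\partial W_a$ converge, uniformly in $a$, to the flat ones with holonomy $\Gamma\subset SU(2)$. The invariant of this flat connection is $\pm1/|\Gamma|$. Indeed, it can be computed on a hyperk\"ahler ALE resolution of $\CC^2/\Gamma$ \cite{Kr}. There $\frac12p_1=-c_2$, and by the Gauss-Bonnet formula $\int c_2$ is the Euler characteristic minus $1/|\Gamma|$.

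Since $2\le|\Gamma|\le\omega/\kappa$, we conclude that $\int_{W_a}|\Rm|^2\ge c$ for large $j$. The coarea formula and the gradient bound on $z_j$ now bound the left side of \eqref{nu} from below. This proves the lemma.
\end{proof}

Lemma \ref{density} and the Vitali covering lemma give $\cH^3(\cS\setminus\cS_2)\le C\nu(Y)\le C\Lambda$. The proof of Theorem \ref{limit} is complete.

\section{$L^4$ bound of Ricci curvature under the Laplacian flow}

In this section we prove Theorem \ref{L4}. Constants may depend on $\varphi_0$, $K$ and $V$. Recall that $\sigma=d\tau=\partial_t\varphi$ and $\chi=\partial_t\psi$. Put $v=\partial_t\tau$, so that $\partial_t\sigma=dv$ is the exterior derivative of $v$. To avoid confusion, we omit the volume form from integrals of functions in this section. Define
\[
E_0=\int|\tau|^2,\qquad E_1=\int|\sigma|^2,\qquad E_2=\int|v|^2,\qquad F=-\int v\wedge v\wedge\varphi .
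\]

The first lemma uses the Chern-Weil identity which is familiar in the torsion-free case \cite[Section 10.2]{Jo}.

\begin{lemm}\label{L2}
At every time, $\int(|\Rm|^2+|\nabla\tau|^2)\le C(1+E_1)$.
\end{lemm}

\begin{proof}
Let $\Omega_{ab}$ be the curvature $2$-forms in an orthonormal frame, so that $\sum|\Omega_{ab}|^2=\frac12|\Rm|^2$. The form $\frac1{8\pi^2}\sum\Omega_{ab}\wedge\Omega_{ab}$ represents $p_1(M)$. Wedging it with the closed form $\varphi$ and using \eqref{split}, we get
\begin{equation}\label{CW}
\int|\Rm|^2=-16\pi^2\big\langle p_1(M)\cup[\varphi_0],[M]\big\rangle+6\int\sum_{a,b}|\pi_7\Omega_{ab}|^2 .
\end{equation}
The stabilizer of $\varphi$ in $\mathfrak{so}(7)$ is $\Lambda^2_{14}$. So the Ricci identity for $\varphi$ bounds the $\Lambda^2_7$-part of each curvature endomorphism by $C|\nabla^2\varphi|$. By the pair symmetry of $\Rm$ and \eqref{pointwise}, we have $\pi_7\Omega_{ab}=O(|\nabla\tau|)$. On the other hand, $d^*\tau=0$, and the Weitzenb\"ock formula gives
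\begin{equation}\label{Weitz}
\int|\nabla\tau|^2\,\le\,E_1+C\int|\Rm||\tau|^2 .
\end{equation}
The last term is at most $CK^2V^{1/2}\|\Rm\|_{L^2}$. Insert this in \eqref{CW} and absorb it into the left side.
\end{proof}

\begin{lemm}\label{heat}
We have $\pi_7v=O(|\tau||\sigma|)$ and $v=-d^*\sigma+O(|\tau||\nabla\tau|)$. In particular,
\begin{equation}\label{FE}
E_2-CE_1\,\le\,F\,\le\,E_2 .
\end{equation}
\end{lemm}

\begin{proof}
Differentiating the first two identities in \eqref{structure} in time gives
\begin{equation}\label{first}
d\chi=v\wedge\varphi+\tau\wedge\sigma,\qquad v\wedge\psi=-\tau\wedge\chi .
\end{equation}
The second of these and \eqref{split} give the bound on $\pi_7v$. Hence $v\wedge\varphi=-*v+O(|\tau||\sigma|)$. By \eqref{evolution} we have $d\chi=*d^*\sigma+O(|\tau||\nabla\tau|)$, and the formula for $v$ follows. Finally, $F=E_2-3\int|\pi_7v|^2$ by \eqref{split}.
\end{proof}

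The next lemma is the counterpart of the interpolation estimates in \cite[Section 4]{TZ}.

\begin{lemm}\label{interpolation}
At every time, $\int(|\nabla\tau|^4+|\nabla^2\tau|^2)\le C(1+E_1+E_2)$.
\end{lemm}

\begin{proof}
Integration by parts gives
\[
\int|\nabla\tau|^4=-\int\big\langle\tau,\nabla_i(|\nabla\tau|^2\nabla_i\tau)\big\rangle\le CK\int|\nabla\tau|^2|\nabla^2\tau|,
\]
and therefore
\begin{equation}\label{GN}
\int|\nabla\tau|^4\,\le\,CK^2\int|\nabla^2\tau|^2 .
\end{equation}
Let $\Delta=\nabla_i\nabla_i$. We commute derivatives in such a way that the curvature is never differentiated:
\begin{align*}
\int|\nabla^2\tau|^2&=\int\langle\nabla_i\nabla_j\tau,\nabla_j\nabla_i\tau\rangle+\int O\big(|\Rm||\tau||\nabla^2\tau|\big),\\
\int\langle\nabla_i\nabla_j\tau,\nabla_j\nabla_i\tau\rangle&=-\int\langle\nabla_j\nabla_i\nabla_j\tau,\nabla_i\tau\rangle=\int|\Delta\tau|^2+\int O\big(|\Rm||\nabla\tau|^2\big).
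\end{align*}
By \eqref{GN}, both error terms are at most $CK\|\Rm\|_{L^2}\|\nabla^2\tau\|_{L^2}$. Hence
\[
\int|\nabla^2\tau|^2\,\le\,2\int|\Delta\tau|^2+CK^2\int|\Rm|^2 .
\]
The Weitzenb\"ock formula and Lemma \ref{heat} give $\Delta\tau=v+O(K|\Rm|+K|\nabla\tau|)$. Now apply Lemma \ref{L2}.
\end{proof}

We turn to the evolution of the three energies. The first formula below is due to Bryant \cite{Br}.

\begin{lemm}\label{energies}
Along the flow,
\begin{align}
E_0'&=-2E_1+\tfrac23\int|\tau|^4,\label{E0}\\
E_1'&\le-E_2+C(1+E_1),\label{E1}\\
F'&\le-\int|dv|^2+C(1+E_1+E_2).\label{F}
\end{align}
\end{lemm}

\begin{proof}
We have $E_0=-\int\tau\wedge\tau\wedge\varphi$, and $\tau\wedge\tau\wedge\sigma$ is exact. By \eqref{first},
\[
E_0'=-2\int\tau\wedge d\chi=2\int\sigma\wedge\chi .
\]
With \eqref{structure} and \eqref{evolution}, this is \eqref{E0}.

Next, $\partial_tg=O(|\sigma|)$, so Lemma \ref{heat} gives
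\[
E_1'\,\le\,2\int\langle d^*\sigma,v\rangle+C\int|\sigma|^3\,\le\,-2E_2+C\int|v||\nabla\tau|+CE_1^{1/2}\Big(\int|\sigma|^4\Big)^{1/2}.
\]
Lemmas \ref{L2} and \ref{interpolation} and Young's inequality yield \eqref{E1}.

For \eqref{F}, differentiate the first identity in \eqref{first} once more:
\[
\partial_tv\wedge\varphi=d(\partial_t\chi)-2v\wedge\sigma-\tau\wedge dv .
\]
Substituting this and using Stokes' theorem, we find
\begin{align*}
F'&=-2\int v\wedge\partial_tv\wedge\varphi-\int v\wedge v\wedge\sigma\\
&=2\int dv\wedge\partial_t\chi+3\int v\wedge v\wedge\sigma+2\int\tau\wedge v\wedge dv .
\end{align*}
The middle term cannot be estimated by its absolute value. However $\sigma=d\tau$, so
\[
\int v\wedge v\wedge\sigma=-2\int\tau\wedge v\wedge dv ,
\]
and only the exterior derivative of $v$ appears. Therefore
\begin{equation}\label{identity}
F'\,=\,2\int dv\wedge\partial_t\chi-4\int\tau\wedge v\wedge dv .
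\end{equation}
Differentiating the formula for $\chi$ in \eqref{evolution} gives $\partial_t\chi=-*dv+O(|\sigma|^2+|\tau||v|)$. Thus
\[
F'\,\le\,-\int|dv|^2+C\int|\sigma|^4+CK^2E_2 ,
\]
and \eqref{F} follows from Lemma \ref{interpolation}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{L4}]
We use the following elementary fact. Suppose that $f\ge0$ on $[0,T)$, that $f'\le C(1+f)$, and that $\int_If\,dt\le C$ for every interval $I$ of length at most $1$. Then $f$ is bounded in terms of $C$ and $f(0)$. Indeed, one applies Gronwall's inequality from time $0$ if $t\le1$, and otherwise from a time in $[t-1,t]$ at which $f\le C$.

Since $E_0\le K^2V$, equation \eqref{E0} gives $\int_IE_1\,dt\le C$. By \eqref{E1} and the fact above, $E_1\le C$. Integrating \eqref{E1} then gives $\int_IE_2\,dt\le C$. By \eqref{FE} there is a constant $C_0$ such that $f=F+C_0$ satisfies $E_2\le f\le E_2+C_0$. By \eqref{F}, the same fact applies to $f$, so $E_2\le C$. Now Lemmas \ref{L2} and \ref{interpolation} and \eqref{pointwise} give \eqref{L4bound}.

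Suppose that $T=\infty$. By \eqref{evolution}, $\int_0^\infty E_0\,dt\le3V$, and $E_0'$ is bounded above by \eqref{E0}. So $E_0\to0$. Then \eqref{E0} shows that $\int_t^{t+1}E_1\,dt\to0$. Since $E_1'$ is bounded above, $E_1\to0$. The curvature is bounded in $L^2$ and $\int|\tau|^4\le K^2E_0$, so \eqref{Weitz} gives $\int|\nabla\tau|^2\to0$. The limit of $\int|\Rm|^2$ now follows from \eqref{CW}.
\end{proof}

\section{Proofs of Theorems \ref{finite} and \ref{infinite}}

\begin{proof}[Proof of Theorem \ref{finite}]
By \eqref{evolution}, the volume form increases with $t$ and stays below $e^{K^2T}$ times its initial value. So Theorem \ref{L4} applies. The volume bound and \eqref{noncollapsing} bound the diameter. Hence all compact subintervals of $[0,T)$ are controlled, with the same constants.

Let $M\setminus\Sigma$ be the open set of points which have a neighborhood $U$ such that $\Theta$ is bounded on $U\times[0,T)$. On compact subsets of $M\setminus\Sigma$ the metrics are uniformly equivalent, and \eqref{Shi} bounds all derivatives of $\partial_t\varphi$. Therefore $\varphi(t)$ converges smoothly there to a closed $G_2$-structure $\varphi(T)$.

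Take any $t_i\to T$. By Theorem \ref{limit}, a subsequence of $(M,\varphi(t_i))$ converges to a singular closed $G_2$-space $Y=\cR\sqcup\cS$. Restrict the Gromov-Hausdorff approximations to $M\setminus\Sigma$. Along a further subsequence they converge to a map $\iota:M\setminus\Sigma\to Y$ with
\[
d_Y\big(\iota(x),\iota(x')\big)=\lim_id_{t_i}(x,x').
\]
The metrics converge smoothly near each $x\in M\setminus\Sigma$. So $\iota$ is injective, and it maps a small ball about $x$ isometrically onto a ball about $\iota(x)$. In particular its image lies in $\cR$.

We claim that $\iota$ is onto $\cR$. Let $y\in\cR$, and let $x_i\in M$ converge to $y$ in the Gromov-Hausdorff sense. By volume convergence, there is a fixed $r>0$ such that Theorem \ref{pseudo} applies to $B_{t_i}(x_i,r)$ for all large $i$. Put $\rho=cr$. Once $T-t_i<\rho^2$, it gives
\[
\Theta\le\rho^{-1}\quad\text{on}\quad B_{t_i}(x_i,\rho)\times[t_i-\rho^2,T).
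\]
This time interval contains the fixed time $s=T-\rho^2$, and the metrics are uniformly equivalent on this region. So $B_{t_i}(x_i,\rho)$ contains $B_s(x_i,\rho')$, for some $\rho'>0$ independent of $i$. After passing to a subsequence, $x_i$ converges to a point $x$ in the compact manifold $(M,g(s))$. Then $\Theta$ is bounded on $B_s(x,\rho'/2)\times[0,T)$, so $x\notin\Sigma$. Moreover $d_{t_i}(x_i,x)\to0$, so $\iota(x)=y$. This proves the claim.

Thus $\iota$ is a Riemannian isometry from $(M\setminus\Sigma,g(T))$ onto $\cR$, and $Y$ is the metric completion of $(M\setminus\Sigma,g(T))$. We may take $\varphi(T)$ as its $G_2$-structure. This space does not depend on the sequence $t_i$, so $(M,g(t))$ converges to it as $t\to T$. Finally, volume convergence gives
\[
\vol_{g(T)}(M\setminus\Sigma)=\cH^7(\cR)=\cH^7(Y)=\lim_{t\to T}\vol_t(M).
\]
The volume forms increase, so $\Sigma$ has measure zero.
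\end{proof}

\begin{proof}[Proof of Theorem \ref{infinite}]
Let $V$ bound the volume, and fix $p=15/4$. By \eqref{pointwise}, \eqref{L4bound}, \eqref{decay} and interpolation,
\begin{equation}\label{small}
\int_M|\Ric|^p\,dv\,\to\,0\quad\text{as }t\to\infty .
\end{equation}

(a) We follow the argument of Calabi and Yau for linear volume growth. Fix $R>1$ and work at time $t_i$ with $i$ large. For any $x$ there is a point $y$ at distance $R+2$ from $x$. Put $d=d_{t_i}(y,\cdot)$. By Theorem \ref{PW}, we have $\Delta d^2\le14+2de$. Test this inequality against the function of $d$ which is $1$ for $d\le R+1$, is $0$ for $d\ge R+3$, and is linear in between. We obtain
\[
R\,\vol_{t_i}B_{t_i}(x,1)\,\le\,\int_{\{R+1<d<R+3\}}d\;dv\,\le\,14V+2(R+3)\int_Me\,dv .
\]
By \eqref{small} and the volume bound, the last integral tends to zero uniformly in $y$. Let $i\to\infty$, and then $R\to\infty$.

(b) Pass to a subsequence with $\diam(M,g(t_i))\le D$. The volume is at least its initial value. So \eqref{comparison} and \eqref{small} provide $\kappa>0$ such that $(M,g(t))\in\mathcal M(\Lambda,\kappa)$ whenever $t$ is large and $\diam(M,g(t))\le D+1$. Here $\Lambda$ is given by Theorem \ref{L4}.

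Let $h>0$ be small. Let $[s_i,t_i]$ be the largest subinterval of $[t_i-h,t_i]$ which ends at $t_i$ and on which the diameter is at most $D+1$. For large $i$ it is controlled, with constants independent of $i$ and $h$. Choose $x,y$ realizing the diameter at time $s_i$. Put $u=d_{s_i}(x,\cdot)$, and let $b$ be the value at time $t_i$ of its transport from time $s_i$. By Lemma \ref{transport}, $\int(b-u)^2\le Ch$. If $h$ is small, noncollapsing shows that each of $B_{s_i}(x,\frac1{10})$ and $B_{s_i}(y,\frac1{10})$ contains a point where $|b-u|\le\frac1{10}$. The gradient bound in the same lemma then gives
\[
\diam(M,g(s_i))\,\le\,(1+Ch^{1/8})D+\tfrac25\,<\,D+1 .
\]
The diameter is continuous in time, so $s_i=t_i-h$.

Theorem \ref{limit} now shows that a subsequence converges in the Cheeger-Gromov sense to a singular closed $G_2$-space $Y$. The convergence is smooth on $\cR$, and $\int|\tau|^2dv\to0$ by \eqref{decay}. Hence $\varphi_Y$ is torsion-free.
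\end{proof}

\end{document}
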